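# O'GRADY'S BOUND $b_2\ge 24$ IS OPTIMAL IN DIMENSION TEN.

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

We start from O'Grady's theorem [O] that the desingularized moduli space $\widetilde{\mathcal M}_4$ is a ten-dimensional irreducible symplectic variety with $b_2\ge 24$. Rapagnetta [R] later showed that $b_2(\widetilde{\mathcal M}_4)=24$. We will prove that no construction can do better.

**(0.1) Theorem.** *Let $X$ be an irreducible symplectic (compact Kähler) manifold of dimension ten. Then $b_2(X)\le 24$.*

Thus $24$ is the exact maximum in dimension ten. The best unconditional bound known to us was $53$, a case of the inequality $b_2\le 8n+13$ in dimension $2n\ge10$ due to Fu, Wang and Zheng [FWZ]. Guan [G] proved that $b_2\le 23$ in dimension four, and [HD] proves the same in dimension at least twenty. The bounds of [KL, BS] depend on conjectures. We do not prove that equality in (0.1) characterizes the deformations of $\widetilde{\mathcal M}_4$, and we do not treat other dimensions.

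The paper is organized as follows. In the first section we deform $X$ to a Lagrangian fibration, as in [FWZ]; this uses the recently proved SYZ conjecture. In the second we prove our main tool, an inequality for local systems with finite monodromy on the plane. It is a relative of Nori's index estimate [N], and its shape was suggested by [BS]. In the third section we apply it to a local system on the Grassmannian of lines in the base, obtaining
$$(b_2+8)(r+2q)\le (r+10)^2,$$
where $r$ is a rank and $q$ an irregularity. The last two sections bound $q$ from below. The plan of passing through root systems and an auxiliary surface is borrowed from [HD], where the types $E_r$ are excluded because the dimension is large. In dimension ten they cannot be excluded: O'Grady's variety, in the model of [LSV], has type $E_6$ and $q=1$, and it gives equality above.

*Conventions.* Intersection cohomology starts in degree $0$. The *drop* of a monodromy transformation $h$ is $\operatorname{rk}(h-1)$. On a curve of genus $g$, a semisimple local system without invariants, of rank $s$ and total drop $d$, has
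$$\dim IH^1=s(2g-2)+d.\tag{0.2}$$
Regular forms with values in a local system with finite monodromy are equivariant forms on a smooth projective model of the Galois cover.

## 1. The Lagrangian fibration.

Except in Section 2, **we assume that $b_2(X)\ge 25$**, and we seek a contradiction.

### 1.1. Set-up.

By the SYZ theorem, in the form used in [FWZ], $X$ deforms to a projective manifold with a Lagrangian fibration $f\colon X\to P$. The base is $P=\mathbf P^5$ [OA]. The fibration survives in the small deformations on which $f^*\mathcal O(1)$ stays algebraic [M3]. Hence we may assume that $X$ has Picard number two, and that $T:=NS(X)^\perp\subset H^2(X;\mathbf Q)$ has Hodge group $SO(T)$. In particular $T$ is simple, and $\dim T\ge 23$.

All fibers $X_b$ are Lagrangian of pure dimension five, and $R^1f_*\mathcal O_X\cong\Omega^1_P$ [M1, M2]. Let $\sigma$ be the symplectic form and $\theta$ an ample class. Let $\mathbb W$ be the restriction of $R^1f_*\mathbf Q$ to the set $j\colon P^0\hookrightarrow P$ of regular values.

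**(1.1.1) Lemma.** *We have $R^1f_*\mathbf Q=j_*\mathbb W$ and $IH^1(P,\mathbb W)=T$. The local system $\mathbb W$ is absolutely irreducible.*

**Proof.** Apply the decomposition theorem. By duality and equidimensionality, a summand of $Rf_*\mathbf Q$ with support of codimension $c$ starts in degree at least $2c$. This gives the first equality. Next, $H^2(X)$ is the sum of $H^2(P)$, $IH^1(P,\mathbb W)$, the invariants of $\wedge^2\mathbb W$, and a space of divisor classes. Since $\sigma$ vanishes on the fibers and the Picard number is two, $IH^1(P,\mathbb W)=T$ and $\wedge^2\mathbb W$ has a single invariant up to scalars.

It follows that $\mathbb W_{\mathbf C}$ is irreducible, or the sum of an irreducible system and its dual. Moreover $\operatorname{End}\mathbb W$ is a simple algebra, of dimension at most four. It therefore embeds in $\operatorname{End}T$, as a Hodge substructure. The only nonzero $SO(T)$-submodule of such small dimension is $\mathbf Q$. **q.e.d.**

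### 1.2. Restriction to subvarieties.

By (1.1.1), $H^1(X_b)$ is the space of local invariants of $\mathbb W$ at $b$. By the Hodge–Riemann relations, the radical of the polarization on this space is its weight zero part. For an irreducible subvariety $Z\subset P$, let $\mathbb W_Z$ be the local system on a dense open $Z^0\subset Z$ with fibers $H^1(X_b)/\text{radical}$.

**(1.2.1) Lemma.** *Let $\dim Z>0$. Then $\operatorname{rk}\mathbb W_Z\ge 2\dim Z$, and $T$ embeds in $IH^1(Z,\mathbb W_Z)$. If $Z$ is a line, the latter has $h^{2,0}\le 1$.*

**Proof.** Let $g\colon Y\to Z$ be a resolution of the components of $f^{-1}Z$ dominating $Z$. Then $\mathbb W_Z$ is the image of $R^1f_*\mathbf Q$ in $R^1g_*\mathbf Q$, hence a direct summand of this variation of Hodge structure. On $Y$ the form $\sigma$ has rank at least $2\dim Y-10=2\dim Z$, and it vanishes on the fibers. So the contraction $\kappa\colon T_bZ\to H^0(\Omega^1_{Y_b})$ is injective for general $b$.

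Since $T$ is simple, $T\to H^2(X_b)$ is zero by strictness. The Leray spectral sequence gives a morphism
$$T\to H^1(Z^0,\mathbb W_Z)\subset H^1(Z^0,R^1g_*\mathbf Q).$$
The piece $F^2$ of the last group consists of logarithmic one-forms with values in the Hodge bundle, and $\sigma$ maps to $\kappa$. Hence $\kappa$ has values in $\mathbb W_Z^{1,0}$, and $T$ embeds in the weight two part, which is $IH^1(Z,\mathbb W_Z)$.

If $Z$ is a line, the canonical extension $\mathcal H$ of $\mathbb W_Z^{0,1}$ is a summand of $R^1g_*\mathcal O_Y$ [Ko]. The map $\Omega^1_P|_Z=R^1f_*\mathcal O_X|_Z\to\mathcal H$ is generically surjective. Thus $h^{0,2}=h^1(\mathcal H)\le h^1(\Omega^1_P|_Z)=1$. **q.e.d.**

**(1.2.2) Lemma.** *Let $\mathbb E$ be an integral variation of Hodge structure of type $(1,0)+(0,1)$ and rank two on a curve. If $IH^1(\mathbb E)$ has $h^{2,0}\le1$, its dimension is at most $20$.*

**Proof.** Let $g$ be the genus. If $\mathbb E$ is constant, then $g\le1$ and the dimension is $4g$. Otherwise the associated minimal elliptic surface has $p_g=\chi+g-1\le1$, and $\dim IH^1\le b_2-2=12\chi+4g-4$. **q.e.d.**

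### 1.3. The discriminant.

Let $\Delta\subset P$ be the union of the hypersurfaces around which $\mathbb W$ has nontrivial monodromy.

**(1.3.1) Proposition.**

1. *The monodromy around a component of $\Delta$ is either unipotent of drop one, or of order $2,3,4$ or $6$ and drop two.*
2. *Some component of $\Delta$ is not a hyperplane.*
3. *The total drop of $\mathbb W$ on a general line $\ell$ is at most $85$.*

**Proof.** By (1.2.1) the monodromy fixes a symplectic subspace of dimension eight. It is quasi-unipotent on the orthogonal plane, and Item (1) follows.

Suppose $\Delta$ is a union of hyperplanes. If $Z$ is a positive-dimensional flat of the arrangement, $\mathbb W_Z$ is defined on its whole open stratum. It is not constant, because $IH^1(Z,\mathbb W_Z)\ne0$. So it has nontrivial monodromy around a flat $Z'$ of codimension one in $Z$. The local invariants along $Z'$ cannot then surject onto $\mathbb W_Z$, whence $\operatorname{rk}\mathbb W_{Z'}\le\operatorname{rk}\mathbb W_Z-2$. Starting from $P$, we reach in four steps a line on which the rank is at most two. Now (1.2.1) and (1.2.2) give $\dim T\le20$, a contradiction.

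For Item (3), let $n_1,n_2$ be the numbers of points of $\ell$ with drop one and two. Let $A$ be the Albanese variety of the generic fiber over $\ell$. Let $\lambda$ be the degree of its Hodge bundle after semistable reduction, divided by the degree of the base change. The bundle $R^1f_*\mathcal O_X|_\ell$ has degree $-6$, and each point of drop two contributes an exponent at least $1/6$. Hence $\lambda+n_2/6\le6$.

We use the function field version of the theorem of de Jong and Shokrieh [dJS]. It implies that the Hodge degree of a semistable principally polarized family is at least $\sum_v I_v$. Here $I_v$ is the mean of $|x|^2$ over the Voronoi cell of the monodromy pairing at $v$. By Zarhin's trick this applies to $(A\times A^\vee)^4$. At a point of drop one the pairing is integral of rank eight, so the cell has volume at least one. Comparison with the ball of volume one gives $I_v\ge \frac{8}{10}\cdot 24^{1/4}/\pi>8\cdot0.07$. Thus $\lambda\ge0.07\,n_1$, and $n_1+2n_2\le 6/0.07<86$. **q.e.d.**

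## 2. An inequality for local systems on the plane.

**(2.1) Proposition.** *Let $\mathbb U$ be a non-constant, absolutely irreducible real local system of rank $r$, with finite monodromy, on the complement of a plane curve. Set*
$$e=\dim IH^1(\mathbf P^2,\mathbb U),\qquad t=\dim IH^2(\mathbf P^2,\mathbb U),\qquad e+w=\dim IH^1(\ell,\mathbb U),$$
*where $\ell$ is a general line. Then*
$$(t+w)(r+e)\le(r+w)^2.$$

**Proof.** We will apply the Hodge index theorem to a class with coefficients in $\operatorname{End}\mathbb U$. Let $\Gamma$ be the branch curve, $U$ the fiber with an invariant scalar product, and $G$ the monodromy group. The total drop on a general line is $d=2r+e+w$.

*Step 1: the pencil.* Blow up a general point and consider the resulting ruled surface. Call $p\in\Gamma$ *special* if it is a singular point, or a point where a fiber is tangent. The tangencies are simple, and the fibers are transverse to all branches at the singular points.

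Near a special point $p$, take a small disc in a nearby fiber. Let $d_p$ be the total drop on this disc, and $r_p$ the codimension of the invariants. Let $e_p$ be the dimension of the stalk $\mathcal H^1(IC(\mathbb U))_p$, and put $m_p=d_p-r_p-e_p$. Thus $m_p$ is the Euler characteristic of the stalk minus that of the disc. At a tangency $d_p=2r_p$ and $e_p=0$. Computing the Euler characteristic of $IC(\mathbb U)$ fiber by fiber gives $t-2e+r=2(2r-d)+\sum m_p$, that is
$$m:=\sum m_p=t+r+2w.\tag{2.2}$$

Make a base change, of degree $\kappa$, after which $\Gamma$ is a union of sections. Blow up points lying on at least two sections until the strict transforms $\Gamma_i$ are disjoint, and call the result $\mathcal P$. The normalization $\Sigma$ of $\mathcal P$ in the $G$-cover is connected and has quotient singularities. We work in
$$\big(H^{1,1}(\Sigma;\mathbf R)\otimes\operatorname{Sym}^2U\big)^G,\qquad D\cdot D'=\frac1{|G|}\int_\Sigma\operatorname{tr}(DD').$$
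Let $L$ be the pull-back of a line. It is nef and big, and the invariant endomorphisms of $U$ are scalars. So the Hodge index theorem gives
$$\kappa r\,D^2\le (D\cdot L)^2.\tag{2.3}$$

*Step 2: classes of curves.* Let $\pi_i$ be the orthogonal projector killing the invariants of the monodromy around $\Gamma_i$. It is flat near $\Gamma_i$, so $\Xi=\sum[\Gamma_i]\pi_i$ is defined.

For each center $z$ of a blow-up, let $V_z$ be the total transform of the exceptional curve. Define $d_z,r_z$ as before, by means of a disc in a general fiber near $z$. The projector $\pi_z$ killing the invariants on that disc is flat near $V_z$. The classes $[V_z]\pi_z$ are orthogonal to each other and to $L$. Before blowing up, each section is numerically equivalent to $L$. Hence
$$\Xi\cdot L=\kappa d,\qquad \Xi^2=\kappa d-\sum d_z,\qquad \Xi\cdot[V_z]\pi_z=d_z,\qquad([V_z]\pi_z)^2=-r_z.$$

*Step 3: a class built from one-forms.* Let $\omega_1,\dots,\omega_{e/2}$ be a basis of the regular $\mathbb U$-valued one-forms on $\mathbf P^2$. Choose it so that $h_{ab}=i\langle\omega_a\wedge\bar\omega_b\rangle$ has integral $\delta_{ab}$ on a general line. Put
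$$\Theta=i\sum_a\big(\omega_a\wedge\bar\omega_a^{\,T}-\bar\omega_a\wedge\omega_a^{\,T}\big).$$
The class $h_{ab}$ has degree zero on the section contracted to the base point of the pencil. So $h_{ab}=\delta_{ab}L-\sum_z(h_z)_{ab}V_z$, where $h_z=\big(\int_{V_z}h_{ab}\big)$ is a semipositive Hermitian matrix. The two-forms $\langle\omega_a\wedge\omega_b\rangle$ descend to $\mathbf P^2$, hence vanish. Therefore
$$\Theta\cdot L=\kappa e,\qquad \Theta^2=-2\sum h_{ab}\cdot h_{ba}=-\kappa e+2\sum_z\operatorname{tr}h_z^2.$$

The restriction of $\omega_a$ to a curve above $\Gamma_i$ takes values in the invariants of the inertia group. Hence $\Theta\cdot\Xi=0$. The form $(1-\pi_z)\omega_a$ comes from a cyclic cover of a neighborhood of $z$, branched at most along the fiber, so it vanishes on the curves above $V_z$. Hence $\Theta\cdot[V_z]\pi_z=2\operatorname{tr}h_z$.

The number $e_z:=2\operatorname{rk}h_z$ is the rank of the restriction of $IH^1(\mathbf P^2,\mathbb U)$ to the normalized curves above $V_z$. Above a small bidisc around $z$, a class in $H^1$ which vanishes on a general fiber is zero. The $IH^1$ of the disc has dimension $d_z-r_z$, so $e_z\le d_z-r_z$.

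Say that $z$ is *full over $p$* if it lies over $p$ and on all the sections coming from branches through $p$. Then $d_z=d_p$ and $r_z=r_p$. Moreover $e_z\le e_p$, because restriction to the disc factors through the stalk at $p$. By transversality there are at least $\kappa$ full centers over a singular point. Over a tangency there are $\kappa/2$ centers, all full, and they have $h_z=0$.

*Step 4: conclusion.* For $x\in\mathbf R$ let
$$D=\Xi+x\Theta+\sum y_z[V_z]\pi_z,$$
where $y_z=2$ over tangencies and $y_z=1$ otherwise. Then $D\cdot L=\kappa(d+ex)$, and $D^2$ is the sum of $\kappa(d-ex^2)$ and of one term for each $z$. Over a tangency this term is $3d_z-4r_z=2m_p$. Over a singular point it is
$$d_z-r_z+2\operatorname{tr}(x^2h_z^2+2xh_z)\ \ge\ d_z-r_z-e_z.$$
This is nonnegative, and it is at least $m_p$ if $z$ is full. Thus $D^2\ge\kappa(d+m-ex^2)$.

Taking $x=-d/(r+e)$ in (2.3), we get $(r+e)(d+m)\le d^2$. Now $d=(r+w)+(r+e)$, and by (2.2) we have $d+m=(t+w)+2(r+w)+(r+e)$. Substituting gives the result. **q.e.d.**

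## 3. A local system on the Grassmannian of lines.

### 3.1. The Radon transform.

Let $\mathbf{Gr}$ be the Grassmannian of lines in $P$. For general $\ell$, write
$$IH^1(\ell,\mathbb W)=T\oplus\mathbb U_\ell$$
as an orthogonal sum. By (1.2.1), $\mathbb U_\ell$ has type $(1,1)$. So $\mathbb U$ is a local system of definite lattices, with finite monodromy group $G$; we give it weight zero. Let $U$ be its rational fiber and $r$ its rank. By (0.2) and (1.3.1),
$$r\le 85-20-23=42.$$

We recall Brylinski's Radon transform [Br], for pure Hodge modules. Let $\mathcal F$ be a simple non-constant perverse sheaf on a plane $\Pi$. Pull it back to the incidence variety and push it forward to $\Pi^*$. The result is the sum of constant complexes and of a simple non-constant perverse sheaf $\mathcal F^\vee$, and $\mathcal F^{\vee\vee}=\mathcal F$ up to a Tate twist. If $\mathcal F=IC(\mathbb V)$ has full support, the constant part is $IH^1(\Pi,\mathbb V)$ in degree one, and $\mathcal F^\vee$ has generic stalk $IH^1(\ell,\mathbb V)/IH^1(\Pi,\mathbb V)$. In particular:

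**(3.1.1).** *If this stalk is zero, there is a local system $\mathbb E$ on an open subset of a curve $B\subset\Pi^*$ such that $p_*\mathbb E$ is the sum of $\mathbb V$ and a constant system. Here $p$ is the projection to $\Pi$ of the ruled surface $\{(\ell,b): \ell\in B,\ b\in\ell\}$.*

Let $\Pi\subset P$ be a general plane. By the Lefschetz theorems, $\mathbb W|_\Pi$ is absolutely irreducible and $IH^1(\Pi,\mathbb W)=T$. Set $2q=\dim IH^1(\Pi^*,\mathbb U)$. A *pencil* is the set of lines through a point in a plane.

**(3.1.2) Proposition.** *We have $r>0$ and $IH^2(\Pi^*,\mathbb U)\cong T$. On a general pencil, $\mathbb U$ is non-constant and absolutely irreducible, with $\dim IH^1=10+2q$. Moreover*
$$2q\le\varphi(r):=\frac{(r+10)^2}{33}-r.\tag{3.1.3}$$

**Proof.** Suppose $r=0$, and apply (3.1.1) to $\mathbb W|_\Pi$. The curve $B$ is not a line, by Item (2) of (1.3.1). Around its dual curve $p_*\mathbb E$ has drop $\operatorname{rk}\mathbb E$. So the weight one variation $\mathbb E$ has rank two. But $IH^1(B,\mathbb E)=IH^1(\ell,\mathbb W)=T$, contradicting (1.2.2).

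Thus $IC(\mathbb W|_\Pi)$ and $IC(\mathbb U|_{\Pi^*})$ are Radon transforms of each other. This gives the statements on pencils. Computing $IH^3$ of the incidence variety through the two projections, we get
$$T(-1)\oplus IH^3(\Pi,\mathbb W)\cong T(-1)\oplus IH^2(\Pi^*,\mathbb U)(-1).$$
So $IH^2(\Pi^*,\mathbb U)\cong T$ by hard Lefschetz. Proposition (2.1) now reads $(b_2+8)(r+2q)\le(r+10)^2$, and $b_2+8\ge33$. **q.e.d.**

### 3.2. Roots.

**(3.2.1) Lemma.** *The group $G$ preserves a root system spanning $U$, and it permutes the irreducible components transitively.*

**Proof.** Let $h\in G$ be the monodromy around the lines tangent to a nonlinear component of $\Delta$. By Picard–Lefschetz theory, the vanishing cycles of $\mathbb U$ at such a line are those of $\mathbb W$ at the point of tangency, with monodromy multiplied by $-1$. By (1.3.1) and finiteness of $G$, $h$ is a reflection, or a rotation of a plane of order $3$, $4$ or $6$.

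In the second case we may replace $h$ by a power having an eigenvalue $\zeta$ of order $3$ or $4$. Write $(1-h)U_{\mathbf Z}=\mathbf Z[\zeta]\alpha$. The projection of $U_{\mathbf Z}$ to the plane of rotation lies in $(1-\zeta)^{-1}\mathbf Z[\zeta]\alpha$. Elements of $(1-\zeta)^{-1}\mathbf Z[\zeta]$ have integral trace, so the reflection in $\alpha$ preserves $U_{\mathbf Z}$.

In both cases the primitive vectors whose reflections preserve $U_{\mathbf Z}$ form a nonempty $G$-stable root system. The lemma follows because $U$ is irreducible. **q.e.d.**

### 3.3. The quadratic forms $Q_x$.

Let $\mathcal Y\to\mathbf{Gr}$ be a smooth projective model of the $G$-cover. For general $b\in P$, let $P_b=\mathbf P(T_bP)\subset\mathbf{Gr}$ be the set of lines through $b$, and let $\mathcal Y_b$ be the induced cover. It is irreducible. Indeed the Stein factorization of $\{(y,b):b\in\ell_y\}\to P$ has a section over the general line, hence has degree one.

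Write $T_{\mathbf{Gr}}=\mathcal S^*\otimes N$, where $\mathcal S,N$ are the tautological bundles of ranks two and four. On $P_b$, the bundle $N$ is the tautological quotient of $T_bP$, and the tangent bundle is $N(1)$.

**(3.3.1) Proposition.** *There is a $G$-equivariant linear map $x\mapsto\sigma_x$ from $U_{\mathbf C}$ to $H^0(\Omega^2_{\mathcal Y})$ with the following properties.*

1. *Generically $\sigma_x$ is a section $Q_x$ of $\wedge^2\mathcal S\otimes\operatorname{Sym}^2N^*$.*
2. *For $v\in T_bP$, the one-form $\omega_{v,x}=Q_x(v,\cdot)$ is regular on smooth projective models of $\mathcal Y_b$.*
3. *If $v\neq0$, then $\omega_{v,x}\ne0$ for some $x$. If $x\ne0$, then $Q_x\neq0$ on $\mathcal Y_b$.*

**Proof.** By semisimplicity we may view $\mathbb U$ as a local system of divisor classes on the varieties $f^{-1}\ell$. For $x\in U$, represent $x\theta^4$ by a family of one-cycles with rational coefficients over an open subset of $\mathcal Y$. By averaging, we can do this linearly and equivariantly in $x$.

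Intersecting with $X_b$, we get zero-cycles $Z_x(y,b)$ parametrized by an open subset of the $\mathbf P^1$-bundle $\{(y,b):b\in\ell_y\}$. They have degree zero, because $U^G=0$. Mumford's trace [Mu] of $\sigma$ along this family is a regular two-form, so it comes from a form $\sigma_x$ on $\mathcal Y$.

Since $X_b$ is Lagrangian, $\sigma_x$ vanishes on $\mathcal Y_b$ for general $b$. This kills its component in $\operatorname{Sym}^2\mathcal S\otimes\wedge^2N^*$, and proves Item (1). The form $\omega_{v,x}$ is the trace along $Z_x(\cdot,b)$ of the one-form $\iota_v\sigma$ on $X_b$. This proves Item (2).

The kernel of the trace map $H^1(X_b)\to H^1(\mathcal Y_b)\otimes U^*$ is a local subsystem of $\mathbb W$. Suppose it is everything. Then the Albanese image of $Z_x(y,b)$ does not depend on $y\in\mathcal Y_b$, and averaging over $G$ shows that it is torsion. Hence the class of the corresponding normal function on $\ell$ vanishes. That class is $x\theta^4$, which is nonzero for $x\ne0$ by hard Lefschetz. So the kernel is zero, which is the first half of Item (3). The second half follows because $U_{\mathbf C}$ is irreducible. **q.e.d.**

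Let $\rho(x)$ be the generic rank of $Q_x$.

**(3.3.2) Lemma.**

1. *The linear space $M_x(y)\subset P$ containing $\ell_y$ and corresponding to $\ker Q_x\subset N$ is constant along $\ker\sigma_x=\mathcal S^*\otimes\ker Q_x$.*
2. *If $x,x'$ are independent and $\rho(x)\ge2$, then $Q_x$ and $Q_{x'}$ are independent at a general point.*
3. *Near a general point of the branch divisor of $\mathcal Y_b\to P_b$, take coordinates $(t,z_2,z_3,z_4)$ in which the divisor is $t=0$. Suppose $x$ becomes invariant on the cover $\tau^l=t$. Then all entries of $Q_x$ in the frame $(\partial_t,\partial_{z_i})$ are regular, except possibly the $(t,t)$ entry, which has a pole of order at most $l-1$ in $\tau$.*

**Proof.** The forms $\omega_{v,x}$ are closed, so locally they are the components of the differential of a map $\mathcal Y_b\to T_b^*P$. The tangent space to its image is $\operatorname{Im}Q_x$, and this is constant along the fibers. As $b$ moves on $\ell_y$, the tangent spaces to these fibers span $\ker\sigma_x$. This proves Item (1).

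If $Q_{x'}=\psi Q_x$ on $\mathcal Y_b$, then $d\psi\wedge\omega_{v,x}=0$ for all $v$. So $\psi$ is constant, contradicting (3.3.1). This proves Item (2).

Regularity of $\omega_{v,x}$ says that $Q_x(v,\partial_{z_i})$ and $\tau^{l-1}Q_x(v,\partial_t)$ are regular for all $v$. Item (3) follows because $Q_x$ is symmetric. **q.e.d.**

## 4. No $Q_x$ has rank one.

**(4.1) Proposition.** *We have $\rho(x)\ge2$ for all nonzero $x\in U$.*

We will use the following consequence of Noether's formula. A minimal surface with $p_g=1$ has $b_2=22-8h^{1,0}-K^2\le 22$. Hence *$T$ does not embed in the $H^2$ of a smooth projective surface with $p_g\le1$.*

**Proof.** Suppose $\rho(x)=1$. Then $M_x(y)$ is a hyperplane, and by (3.3.2) the map $M_x\colon\mathcal Y\dashrightarrow P^*$ has fibers of dimension at least six. The lines in a hyperplane depend on six parameters, so the image is a surface $S$. Let $I\to S$ be the Grassmann bundle of pairs (hyperplane, line in it), and let $p\colon I\to\mathbf{Gr}$ be the projection.

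The form $\sigma_x$ descends to the Stein factorization $S'$ of $M_x$. Since $x\mapsto\sigma_x$ is injective, $x$ is fixed by the Galois group of $\mathcal Y$ over $I\times_SS'$. So $\mathbb U_{\mathbf C}$ is a summand of $p_*\mathbb L$, for some irreducible complex local system $\mathbb L$ with finite monodromy on an open subset of $S$.

Generically, $I\times_{\mathbf{Gr}}I$ is the union of the diagonal and of a Grassmann bundle over $S\times S$. Hence
$$\dim\operatorname{Hom}(p_*\mathbb L,p_*\mathbb L')=\dim\operatorname{Hom}(\mathbb L,\mathbb L')+h^0(\mathbb L)h^0(\mathbb L').$$
Thus either $\mathbb L$ is trivial and $p_*\mathbb L=\mathbb U_{\mathbf C}\oplus\mathbf C$, or else $p_*\mathbb L=\mathbb U_{\mathbf C}$ and $\mathbb L\cong\overline{\mathbb L}$. Over $\Pi^*$, the map $p$ is a general linear projection $S\to\Pi^*$. So if $\mathbb L$ is trivial, (3.1.2) embeds $T$ in the $H^2$ of a resolution of $S$, which has $p_g=1$. Therefore $\mathbb L$ is nontrivial. Let $s$ be its rank.

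We claim that $q=0$. We have
$$IH^1(\Pi^*,\mathbb U_{\mathbf C})=IH^1(S,\mathbb L)=IH^1(\mathbf{Gr},\mathbb U_{\mathbf C}).$$
By the decomposition theorem for the point-line flag variety, the last group is, up to twist, a Hodge substructure of $IH^2(P,\mathbb W)\subset H^3(X)$. The Hodge group of $H^*(X)$ is the image of $\operatorname{Spin}(T)$, and odd cohomology is a sum of representations not descending to $SO(T)$ (see [GKLR, §2]). So $q\neq0$ would give $2q\ge2^{11}$. This contradicts (3.1.3), as $r\le42$.

The preimage of a general pencil through $b$ is a hyperplane section of $S$. Let $C$ be its normalization, of genus $g$. Let $d$ be the total drop of the irreducible system $\mathbb L|_C$, and let $\mathcal E$ be the bundle of regular $\mathbb L$-valued one-forms on $C$. Then
$$10=s(2g-2)+d,\qquad h^0(\mathcal E)=\chi(\mathcal E)=5.$$
The forms $\sigma_x$ constitute a regular $\mathbb L$-valued two-form on $I$, which must come from $S$. Hence the five sections of $\mathcal E$ given by (3.3.1) lie in a line subbundle $\mathcal F$. Their ratios are the coordinates of the map $C\to\mathbf P^4$, which is birational onto its image.

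*Case $s=1$.* Here $\mathbb L$ defines a double cover $\widetilde S$ of $S$, and $\mathcal E=K_C\otimes\eta$, where $\eta$ is nontrivial and $\eta^2$ is the class of the reduced branch divisor. If $a$ is a base point of $\mathcal E$, then $h^0(\eta^{-1}(a))>0$. So either $\eta=\mathcal O(a)$ and $g=5$, or $\eta=\mathcal O(a-a')$ and $g=6$. In both cases $2a$ moves, so $C$ is hyperelliptic, and the map to $\mathbf P^4$ is given by a subsystem of $|K_C|$. This contradicts birationality.

Thus $\mathcal E=\mathcal O_C(1)$. By adjunction, the canonical class of a resolution of $\widetilde S$ has degree zero on the preimage of $C$, which is nef and big. So this resolution has $p_g\le1$. Its $H^2$ contains $T$, a contradiction.

*Case $s\ge2$.* Now $g\le3$, so $\mathcal F$ is nonspecial and $\chi(\mathcal E/\mathcal F)=0$. By parabolic stability of irreducible unitary systems [MS], the proper quotient $(\mathcal E/\mathcal F)\otimes K_C^{-1}$ has positive degree. Hence $g=0$, $\deg\mathcal F=4$ and $d=2s+10$. So $S$ is a nondegenerate quartic surface in $\mathbf P^5$: a Veronese surface, a smooth scroll, or a cone.

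On its minimal resolution, let $C'$ be a general member of a base-point free complete system of smooth rational curves, of dimension $a\ge1$. Then $\mathbb L|_{C'}$ has no invariants. For $a\ge2$ this is Bertini's theorem. For $a=1$, invariants would make $\mathbb L$ trivial on the rulings, and it would carry no two-form. Contracting our two-form with normal vector fields gives $a$ independent one-forms on $C'$. By (0.2), the total drop on $C'$ is at least $2s+2a$.

The total drop is the intersection number with the branch divisor weighted by drops. If $S$ is smooth, $C$ is linearly equivalent to the sum of two such curves, with $a_1+a_2=4$. If $S$ is a cone, $C\sim E+4F$, where $F$ is a ruling and $C\cdot E=0$, and the curve $E$ contributes at most $s$ to the drop on $F$. In both cases $d\ge4s+8$. This contradicts $d=2s+10$. **q.e.d.**

## 5. Proof that $b_2(X)\le24$.

We will contradict (3.1.3) for each $1\le r\le42$.

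### 5.1. The case $r\le9$.

Let $\Lambda\subset P_b$ be a very general plane, and let $e,w$ be the invariants of $\mathbb U|_\Lambda$ defined in (2.1). They are even, $e+w=10+2q$, and $e\ge10$ by (3.3.1) and the Lefschetz theorem.

Suppose $w=0$. By (3.1.1), $\mathbb U|_\Lambda$ is a summand of some $p_*\mathbb E$. Take a nonzero $x\in U$ coming from one sheet of $p$. Regular one-forms on a ruled surface come from the base, so the restrictions of the $\omega_{v,x}$ to $\Lambda$ are pointwise proportional. As $\Lambda$ is very general and $U$ is countable, this contradicts (4.1). Hence $w\ge2$, and $q\ge1$.

The function $\varphi$ is convex and $\varphi(4)=\varphi(9)<2$. This excludes $4\le r\le9$. If $r\le3$, then $\varphi(r)<4$, so $q=1$, $e=10$ and $w=2$. Proposition (2.1) gives $2(r+10)\le(r+2)^2$, which is false.

### 5.2. Two estimates on a pencil.

From now on $10\le r\le42$. Suppose $U=U_1\oplus\dots\oplus U_k$, where the blocks have dimension $s$ and are permuted transitively by $G$. On a general pencil through $b$ we have $N=\mathcal O(1)\oplus\mathcal O^3$, and the first summand corresponds to the direction of the pencil. The blocks define a connected cover $\pi\colon C\to\mathbf P^1$ of degree $k$, carrying a local system with fiber $U_1$. Let $g$ be the genus of $C$ and $d$ the total drop. Then
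$$10+2q=s(2g-2)+d.\tag{5.2.1}$$

Let $\Omega\subset U_1\setminus0$ be a finite set preserved by the stabilizer of $U_1$. For $h$ in this stabilizer, let $\operatorname{ind}(h)$ be $|\Omega|$ minus the number of cycles of $h$ on $\Omega$. Choose $\gamma$ such that
$$\operatorname{ind}(h)\le\gamma\,|\Omega|\operatorname{rk}\big((h-1)|_{U_1}\big)\quad\text{for all }h.$$
Let $\bar\rho\ge2$ be the mean of $\rho$ on $\Omega$. Call $U_1$ *binary* if, at a general point, all $Q_x$ with $x\in U_1$ lie in $\operatorname{Sym}^2\mu$ for one two-dimensional subspace $\mu\subset N^*$.

**(5.2.2) Lemma.** *We have $2g-2+\gamma d\ge\Psi$, where $\Psi=\bar\rho k$ in general, and $\Psi=2k+4$ if $U_1$ is binary.*

**Proof.** Let $C_x$ be the cover of the pencil defined by the orbit of $x\in\Omega$, and $D_x$ its degree. Let $N_x$ be the quotient of the pull-back of $N$ by the saturated kernel of $Q_x$. The discriminant of $Q_x$ is a nonzero rational section of $(\det N_x)^{-2}\otimes\mathcal O(-\rho(x))$. By Item (3) of (3.3.2), its poles are bounded by the ramification divisor. So the ramification of $C_x$ has degree at least $\rho(x)D_x+2\deg N_x$.

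Since the pencil is general, $\mathcal O(1)\to N_x$ is nonzero, and hence $\deg N_x\ge D_x$. Sum over the orbits in $G\Omega$. The total degree is $k|\Omega|$, and the total ramification is at most $|\Omega|(2g-2+2k+\gamma d)$. This gives the first inequality.

In the binary case each $N_x$ is the pull-back of the bundle $\mu^*$ on $C$. It suffices to show that $\deg\mu^*\ge k+2$. By Item (1) of (3.3.2), the lines $\mathbf P(\mu)\subset\mathbf P(T_b^*P)$ form an irreducible family of dimension two. By Item (3) of (3.3.1), they do not lie in a hyperplane. So they sweep out a hypersurface of degree at least two.

Let $A\subset T_b^*P$ be the three-dimensional annihilator of the plane of the pencil. The line bundle $\mu\cap A$ maps $C$ onto the section of our hypersurface by the general plane $\mathbf P(A)$, so its dual has degree at least two. This dual is the quotient of $\mu^*$ by the saturation of $\pi^*\mathcal O(1)$. **q.e.d.**

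If $\gamma s\ge1$, combining (5.2.1), (5.2.2) and $g\ge0$ gives
$$2q\ge(\Psi+2)/\gamma-2s-10.\tag{5.2.3}$$

**(5.2.4) Lemma.** *Let $j$ be the rank of the map $N\to U_{1,\mathbf C}^*$, $v\mapsto(x\mapsto Q_x(u,v))$, at a general point and for general $u\in N$. If $j\ge3$, then $2q\ge10k-12$.*

**Proof.** Let $\mathcal E$ be the bundle of regular $U_1^*$-valued one-forms on $C$, so that $h^0(\mathcal E)=5+q$. The forms $\omega_{v,x}$ give a map $\pi^*N\to\mathcal E$ of rank $j$. It is nonzero on $\pi^*\mathcal O(1)$, so its image has degree at least $k$.

Consider a point where $\pi$ has ramification index $l$. By Item (3) of (3.3.2), the vectors $\partial_{z_i}$ map to regular multiples of $dt$. So a subbundle of corank one maps to sections of $\mathcal E$ vanishing to order $l-1$. Hence the saturation $\mathcal F$ of the image has degree at least $k+(j-1)(2g-2+2k)$. Therefore
$$5+q\ge\chi(\mathcal F)\ge(2j-1)k+(j-2)(g-1)\ge5k-1.$$
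**q.e.d.**

### 5.3. The case $r\ge10$.

We go through the types of the root system of (3.2.1), and show in each case that $2q>\varphi(r)$. Our lower bounds will be concave and $\varphi$ is convex, so only the ends of each range need checking. The relevant values are
$$\varphi(10)<2.2,\quad\varphi(12)<2.7,\quad\varphi(14)<3.5,\quad\varphi(16)<4.5,\quad\varphi(40)<35.8,\quad\varphi(42)<40.$$
To find $\gamma$ we use that $\operatorname{ind}$ is subadditive, and that an element $h$ of a Weyl group is a product of $\operatorname{rk}(h-1)$ reflections [C].

*Types $A_1$, $A_3$, $B$, $C$, and $D$ other than $D_4$.* Here $G$ acts by signed permutations. Take the coordinate lines as blocks, so that $s=1$, $k=r$ and $\gamma=1/2$. By (5.2.1) and (5.2.2), $2q\ge2r-10>\varphi(r)$.

In the remaining cases the blocks are the spans of the irreducible components.

*Types $A_2$, $G_2$.* Take the roots as $\Omega$, and $\gamma=1/2$. Then (5.2.3) gives $2q\ge2r-10$ again.

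*Type $A_s$ with $s\ge4$.* Let $\Omega$ consist of the $s+1$ weights of the standard representation and their negatives. A permutation $w$ has $\operatorname{ind}(w)=2\operatorname{rk}(w-1)$. If $w$ has $c$ cycles of even length, then $-w$ has drop $s-c\ge(s-1)/2$, and index at most $2(s-c)+2$. So we may take $\gamma=1/(s-1)$. Then
$$2q\ge2(r-k)-12\ge\tfrac32r-12>\varphi(r).$$

*Types $D_4$, $F_4$.* Let $\Omega$ be the set of $24$ long roots. The stabilizer acts through $W(F_4)$, whose reflections have index $9$ or $6$. So $\gamma=3/8$, and $2q\ge(4r-38)/3>\varphi(r)$ for $12\le r\le40$.

*Types $E_6$, $E_7$, $E_8$.* Here $k\ge2$. If $j\ge3$, then (5.2.4) gives $2q\ge\frac54r-12>\varphi(r)$ for $12\le r\le42$. So assume $j\le2$, and let $\Omega$ be the set of roots.

A reflection has index $21$, $33$, $57$ respectively, so we may take $1/\gamma=24/7$, $42/11$, $80/19$. For $E_6$ we must also check the elements $-w$ with $w\in W(E_6)$. If the drop is at least four there is nothing to prove. If it is three, the order is at most six and the index is at most $60$. If it is smaller, $w$ is an involution of type $4A_1$ [C]; then the drop is two and the index is at most $36$.

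**(5.3.1) Claim.** *Either $U_1$ is binary, or $\bar\rho>2.9$.*

**Proof.** Let $\mathcal Q$ be the span of the $Q_x$, $x\in U_1$, at a general point. By (4.1) and Item (2) of (3.3.2), distinct pairs $\pm\alpha$ of roots give distinct points of $\mathbf P(\mathcal Q)$. Since $j\le2$, the linear system $\mathcal Q$ maps $\mathbf P(N)$ onto a curve. A quadric has at most two components, so this curve is a line or a conic. If it is a conic, $U_1$ is binary. So assume that $\dim\mathcal Q=2$ and that $U_1$ is not binary.

If at most three points of $\mathbf P(\mathcal Q)$ have rank less than three, then $\bar\rho\ge3-3/36$. Otherwise all $3\times3$ minors vanish identically on $\mathcal Q$. Then $\mathcal Q$ has a basis $q_1=\xi\zeta_1$, $q_2=\xi\zeta_2$, with $\xi,\zeta_1,\zeta_2$ independent linear forms.

Locally on $\mathcal Y_b$, write $Q_x=y_1(x)q_1+y_2(x)q_2$, where $y_1,y_2$ are $U_{1,\mathbf C}^*$-valued functions. Since the forms $\omega_{v,x}$ are closed,
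$$dy_1\wedge q_1(v,\cdot)+dy_2\wedge q_2(v,\cdot)\equiv0\pmod{y_1,y_2}.$$
By Cartan's lemma, the components of $dy_i$ modulo $y_1,y_2$ lie in the span of $q_1(v,\cdot)$ and $q_2(v,\cdot)$ for every general $v$. These spans have zero intersection. So the plane $\langle y_1,y_2\rangle$ is constant, and $Q_x=0$ for some $x\neq0$. This contradicts (3.3.1). **q.e.d.**

Thus (5.2.3) holds with $\Psi=\min(2.9k,\,2k+4)$. At the ends of the ranges it gives:

| Type | Range of $r$ | At the smallest $r$ | At the largest $r$ |
|---|---|---|---|
| $E_6$ | $12\le r\le42$ | $2q>4.7$ | $2q>46$ |
| $E_7$ | $14\le r\le42$ | $2q>5.7$ | $2q>44$ |
| $E_8$ | $16\le r\le40$ | $2q>6.8$ | $2q>41$ |

In every case $2q>\varphi(r)$, contradicting (3.1.3). This proves Theorem (0.1).
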